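# Sárközy's conjecture on smooth numbers holds below the square root

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sárközy conjectured that, for $0<\varepsilon<1$, the set of integers $n$ with no prime factor exceeding $n^\varepsilon$ is not a sumset, even after finitely many changes. We prove this for every $\varepsilon<1/2$. More generally, we prove it for every nondecreasing smoothness bound with $2\le y(n)\le n^\theta$, where $\theta<1/2$. In the same range we show that the shifted smooth numbers are not a product set. Both statements were previously known for $y(n)<2^{-32}\log n$.

## 1. Introduction

Let $P^+(n)$ be the largest prime factor of $n$, with $P^+(1)=1$. For a nondecreasing function $y:[1,\infty)\to(0,\infty)$, put
$$\mathcal F_y=\{n\in\mathbb N: P^+(n)\le y(n)\}.$$
Write $S\sim T$ if $S$ and $T$ differ in finitely many elements.

**Conjecture (Sárközy [9]).** If $0<\varepsilon<1$ and $y(n)=n^\varepsilon$, there are no $A,B\subset\mathbb N$ with $|A|,|B|\ge2$ and $A+B\sim\mathcal F_y$.

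This is the analogue for smooth numbers of Ostmann's inverse Goldbach conjecture. A proof of Ostmann's conjecture was recently announced in [6]; we do not use it.

### Previous results

- Elsholtz and Harper [1] considered $(\log n)^D\le y(n)\le n^\kappa$, where $D$ is a large constant, $\kappa$ is a small constant, and $y$ satisfies a regularity condition. They excluded decompositions into *three* summands. For two summands, they showed that both counting functions must be $O(\sqrt x\log^4x)$.
- Győry, Hajdu and Sárközy [3] used $S$-unit equations to exclude decompositions into two summands when $y(n)\to\infty$ and $y(n)<2^{-32}\log n$. In that range they also excluded $A\cdot B\sim\mathcal F_y+1$.

To my knowledge, the conjecture itself has not been established in the literature for any value of $\varepsilon$.

### New results

In all three theorems, $\theta<1/2$ is fixed and $y$ is any nondecreasing function with
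$$2\le y(n)\le n^\theta\qquad\text{for all large }n.$$

**Theorem 1.** *There are no $A,B\subset\mathbb N_0$ with $|A|,|B|\ge2$ and $A+B\sim\mathcal F_y$. In particular, Sárközy's conjecture holds for all $0<\varepsilon<1/2$.*

**Theorem 2.** *There are no $A,B\subset\mathbb N$ with $|A|,|B|\ge2$ and $A\cdot B\sim\mathcal F_y+1$.*

For the sets in Sárközy's conjecture, deleting a set of density zero does not help.

**Theorem 3.** *Suppose also that $y(n)\ge n^c$ for some $c>0$ and all large $n$. Let $A,B\subset\mathbb N_0$ satisfy $|A|,|B|\ge2$, and suppose that $(A+B)\setminus\mathcal F_y$ is finite. Then $\mathcal F_y\setminus(A+B)$ has positive upper density.*

The range $1/2\le\varepsilon<1$ of the conjecture is not settled here. In that range all the forbidden primes lie beyond the reach of the large sieve.

### Method

A theorem of Ruzsa [8] shows that one summand has $O(y(2x)\log x)$ elements up to $x$. Together with the bound of Elsholtz and Harper, this already gives the conjecture for sufficiently small $\varepsilon$. That observation appears to have gone unnoticed. The full range needs three further arguments.

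1. For polylogarithmic $y$, we replace $S$-unit equations by a count of the divisors of $(a_1+b)(a_2+b)$ near its square root (§3).
2. For $1/4\le\varepsilon<1/2$, the large sieve only bounds the product of the two counting functions by $O(x)$, which is no contradiction. If both summands are infinite, a fourth moment shows that the sums are divisible by primes below $x^{1/4}$ with the usual frequency. This yields incompatible upper and lower bounds for that product (§6).
3. If one summand is finite, we reweight the integers so that $n$ is more likely to be smooth, while the pairwise statistics of its neighbours do not change (§7). This uses Tao's entropy decrement method and a theorem of Teräväinen.

## 2. Preliminaries

For $S\subset\mathbb N_0$, let $S(x)=|S\cap[0,x]|$. Write $\mathcal F=\mathcal F_y$, with counting function $F(x)$. The letter $p$ denotes a prime. The functions $\omega$, $\tau$, $\Lambda$, $\varphi$ have their usual meanings. Implied constants may depend on $y$, $A$, $B$ and other fixed parameters.

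### Quoted results

Let $\Psi(x,z)$ count the $z$-smooth positive integers up to $x$.

**(D) Smooth numbers** (see [4]). Uniformly for bounded $u$, we have $\Psi(x,x^{1/u})=(\rho(u)+o(1))x$. Dickman's function $\rho$ is positive, continuous and nonincreasing. It equals $1$ on $[0,1]$ and $1-\log t$ on $[1,2]$. For $t>1$,
$$t\rho'(t)=-\rho(t-1),\qquad t\rho(t)=\int_{t-1}^t\rho(v)\,dv.$$
For fixed $K>1$, we have $\Psi(x,(\log x)^K)=x^{1-1/K+o(1)}$.

**(LS1) The large sieve** ([5, Ch. 7]). If a set of integers in $[1,x]$ avoids $\nu(p)$ classes modulo each $p\le\sqrt x$, then its size is $O\big(x/\sum_p\nu(p)/p\big)$.

**(LS2) The multiplicative large sieve** ([5, Ch. 7]). If $m$ is uniformly distributed on a set of integers $M\subset[1,N]$, then
$$\sum_{q\le Q}\ \sum_{\chi\bmod q\ \mathrm{primitive}}|\mathbb E\chi(m)|^2\ll\frac{N+Q^2}{|M|}.$$

**(T) Pairs of smooth numbers** (Teräväinen [13]). Fix $0<\varepsilon<1$ and an integer $h\ne0$. Let $s$ be the indicator function of the $x^\varepsilon$-smooth integers. Then, as $x\to\infty$,
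$$\frac1{\log\log x}\sum_{x/\log x\le n\le x}\frac{s(n)s(n+h)}n\longrightarrow\rho(1/\varepsilon)^2.$$
This is [13, Theorem 1.4] with $g_1=g_2=s$. Its hypothesis is the classical equidistribution of $s$ in residue classes to fixed moduli.

### A common setting

Let $a\circ b$ denote $a+b$ in the additive problem and $ab-1$ in the multiplicative problem. To prove Theorems 1 and 2, we assume that $A\circ B\sim\mathcal F$ and derive a contradiction.

Since $\mathcal F$ is infinite, one of the two sets, say $B$, is infinite. For distinct $a_1,a_2\in A$, the polynomial $(a_1\circ t)(a_2\circ t)$ is a product of two non-proportional linear factors. By Pólya's theorem [7], its largest prime factor tends to infinity with $t$. This settles the case of bounded $y$.

From now on $y\to\infty$. Hence, for all large $x$,
$$\text{every element of }(A\circ B)\cap[1,x]\text{ is }y(x)\text{-smooth.}\tag{1}$$
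This also holds under the hypotheses of Theorem 3.

In the additive case, the next lemma is a weak form of Ruzsa's theorem [8]. See [10] for related results on shifted products. The proof is in the spirit of Gallagher's larger sieve [2].

**Lemma 1.** *Let $x,z\ge2$. Let $U,V$ be sets of integers in $[2,x]$ such that every element of $U\circ V$ is $z$-smooth. Then $\min(|U|,|V|)\ll z\log x$.*

*Proof.* We may assume $|U|=|V|=k\ge1$. Choose $u,u'\in U$ and $v,v'\in V$ uniformly and independently. The relation $q\mid u\circ v$ pairs each class of $u$ modulo $q$ with at most one class of $v$, and conversely. Therefore
$$\mathbb P(q\mid u\circ v)\le c(q):=\tfrac12\mathbb P(q\mid u-u')+\tfrac12\mathbb P(q\mid v-v').$$
By Cauchy–Schwarz, $c(q)\ge1/q$.

Choose an absolute constant $C$ with $\sum_{z<p\le Cz}(\log p)/p\ge1$. Let $\mathcal Q$ consist of the primes in $(z,Cz]$ and the prime powers $p^j\le x^2$ with $p\le z$. Since $\max(u,v)\le u\circ v\le x^2$,
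$$1+\mathbb E\log\max(u,v)\le\sum_{q\in\mathcal Q}\Lambda(q)c(q).$$
Separating the events $u=u'$ and $v=v'$, we see that the right side is at most
$$\tfrac12\mathbb E\log\max(u,u')+\tfrac12\mathbb E\log\max(v,v')+\frac1k\sum_{q\in\mathcal Q}\Lambda(q).$$
If $G_U,G_V$ are the distribution functions of $u,v$, then
$$2\mathbb E\log\max(u,v)-\mathbb E\log\max(u,u')-\mathbb E\log\max(v,v')=\int_1^x(G_U-G_V)^2\frac{dt}t\ge0.$$
Hence $k\le\sum_{q\in\mathcal Q}\Lambda(q)\ll z\log x$. ∎

By (1) and Lemma 1,
$$\min(A(x),B(x))\ll\begin{cases}y(x^2)\log x&\text{in both problems},\\ y(2x)\log x&\text{in the additive problem}.\end{cases}\tag{2}$$

The function $y$ falls into one of three cases.

- **Case I.** For some $D\ge1$, we have $y(X)\le(\log X)^D$ for arbitrarily large $X$.
- **Case II.** $\log y(x)/\log\log x\to\infty$ and $\liminf\log y(x)/\log x=0$.
- **Case III.** For some $c>0$, we have $y(x)\ge x^c$ for all large $x$.

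Sections 3 and 4 treat Cases I and II of both problems. Sections 5–7 prove Theorem 3, which contains Case III of Theorem 1. Section 8 treats Case III of Theorem 2.

## 3. Case I: very smooth numbers

**Lemma 2.** *If $N>1$ is $Y$-smooth, then*
$$\sum_{\substack{d\mid N\\ \sqrt{N/Y}\le d\le\sqrt{NY}}}2^{-\omega(d)}\gg\frac{\tau(N)^{1/2}}{\log N}.$$

*Proof.* Let $\mathcal W$ be the set of divisors in the sum, and put $v(d)=2^{-(\omega(d)+\omega(N/d))/2}$. The set $\mathcal W$ is invariant under $d\mapsto N/d$. So, by the AM–GM inequality, the sum is at least $\sum_{d\in\mathcal W}v(d)$. Writing $N=p_1^{e_1}\cdots p_r^{e_r}$, we have
$$\sum_{d\mid N}v(d)=\prod_i\Big(\sqrt2+\frac{e_i-1}2\Big)\ge\prod_i(e_i+1)^{1/2}=\tau(N)^{1/2}.$$

Given $d=\prod p_i^{f_i}$, walk from $d$ to $N/d$ as follows. Change the first exponent from $f_1$ to $e_1-f_1$ in unit steps, then do the same for the second exponent, and so on. Each step changes the divisor by a factor of at most $Y$, and $\sqrt N$ lies between the endpoints. So the walk visits some $d'\in\mathcal W$.

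Each local factor of $v$ equals $2^{-1/2}$ or $2^{-1}$, and is invariant under $f_i\mapsto e_i-f_i$. Thus $v(d)\le\sqrt2\,v(d')$. Moreover, $d$ is determined by $d'$, the index $i$ being changed when $d'$ is visited, and $f_i$. So each $d'$ arises from at most $\sum_i(e_i+1)\ll\log N$ divisors $d$. The lemma follows. ∎

Let $X\to\infty$ through values with $y(X)\le L^D$, where $L=\log X$. Put $R=L^{D+1}$.

**Choice of scale.** On $[X^{1/4},X^{1/3}]$, the function $\Phi(t)=F(t)y(t)^{\log R}$ is nondecreasing and lies between $1$ and $X^2$. This interval contains at least $L/(25\log R)$ consecutive intervals of the form $[x/R,xR]$. For one of them, $\Phi(xR)\le R^{50}\Phi(x/R)$. Fix such an $x$ and put $Y=y(xR)$. Then $Y\to\infty$, and
$$Y\le L^D,\qquad Y\le e^{50}y(x/2),\qquad F(xR)\le R^{50}F(x).\tag{3}$$

**A lower bound for $F(x)$.** Let $\ell=\lfloor(\log Y)^2\rfloor$. By (3), we can choose $\ell$ odd primes not exceeding $y(x/2)$. Any product of these primes with exponents in $[0,\sqrt L]$ is at most $Y^{\ell\sqrt L}\le x$. Multiplying each product by a suitable power of $2$ gives distinct elements of $\mathcal F\cap(x/2,x]$. Hence
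$$F(x)\ge L^{\ell/2}.\tag{4}$$

**An upper bound for $F(x)$.** By (2) and symmetry, we may assume $A(2x)\ll L^{D+1}$. Fix $a_1<a_2$ in $A$, and put $f(b)=(a_1\circ b)(a_2\circ b)$ and $C_0=a_2+1$. Choose a constant $b_0$ such that every $b\in B$ with $b\ge b_0$ satisfies
$$y(b)\ge2,\qquad a_i\circ b\in\mathcal F\cap[b/2,C_0b]\quad(i=1,2).$$
Let $B'=B\cap[b_0,2x]$. Since $F(x)\le A(2x)B(2x)+O(1)$, it follows from (4) that
$$|B'|\ge F(x)L^{-O(1)}.\tag{5}$$

For $b\in B'$, apply Lemma 2 to $N=f(b)$. Every divisor $d$ that occurs is $y(C_0b)$-smooth and satisfies
$$\frac b{2\sqrt Y}\le d\le C_0b\sqrt Y.$$
Fix a power of two $2^j\in[2C_0\sqrt Y,4C_0\sqrt Y)$. Then $C_0b\le2^jd\le8C_0^2Yx\le xR$, and so $2^jd\in\mathcal F$. Thus at most $F(xR)$ values of $d$ occur in total.

The polynomial $f$ has at most two roots modulo each power of $p$, except for finitely many $p$, where it has $O(1)$ roots. So it has $O(2^{\omega(d)})$ roots modulo $d$. Since $b\le2d\sqrt Y$, each $d$ occurs for $O(\sqrt Y\,2^{\omega(d)})$ values of $b$. Summing Lemma 2 over $b$, and using (3) and (5), we obtain
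$$\sum_{b\in B'}\tau(f(b))^{1/2}\ll L\sqrt Y\,F(xR)\le L^{O(1)}|B'|.$$
Consequently, for some constant $C$, at least half of the $b\in B'$ satisfy $\tau(a_1\circ b)\le L^C$.

The integers $a_1\circ b$ are distinct and $Y$-smooth. Take $\sigma=2+\log Y/\log2$, so that $\zeta(\sigma)\le1+1/Y$. Then
$$\tfrac12|B'|\le L^{C\sigma}\sum_{P^+(n)\le Y}\tau(n)^{-\sigma}=L^{C\sigma}\zeta(\sigma)^{\pi(Y)}\le eL^{C\sigma}.$$
By (5), $F(x)\le L^{O(\log Y)}$. This contradicts (4), because $Y\to\infty$.

## 4. Case II: the intermediate range

As in [1], we sieve inside the smooth numbers. Let $x\to\infty$ through values with $y(4x^2)=x^{o(1)}$. By (2) and symmetry, we may assume that $A'=A\cap[0,2x]$ has size $k$ with $2\le k\le x^{o(1)}$. Put
$$M=\{m\in(\sqrt x/2,\sqrt x]:P^+(m)\le y(x/4)\}.\tag{6}$$
Multiplication by powers of $2$ shows that $|M|\gg\Psi(\sqrt x,y(x/4))/\log x$. So (D) gives $|M|=x^{1/2-o(1)}$.

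Let $n=mm'$, with $m,m'$ independent and uniform in $M$. Then $n\in\mathcal F\cap(x/4,x]$, and each value of $n$ has probability at most $1/|M|$. Hence, for some $a\in A'$,
$$\mathbb P\big(n=a\circ b\text{ for some }b\in B\cap[2,2x]\big)\ge\frac1k-\frac2{|M|}=\frac{1-o(1)}k.\tag{7}$$

Let $\mathcal P$ be the set of primes in $(x^{1/100},x^{1/10}]$ that divide no nonzero element of $A'\cup(A'-A')$. Only $O(k^2)$ primes are excluded, so
$$\lambda:=\sum_{p\in\mathcal P}\frac1{p-1}=\log10+o(1).$$
On the event in (7), no $p\in\mathcal P$ divides $a'\circ b$ for any $a'\in A'$, by (1). Thus, for each $a'\ne a$, the integer $n$ avoids the class $a-a'\pmod p$ in the additive problem, and the class $a/a'-1\pmod p$ in the multiplicative problem. These classes form a set $\Omega_p$ of $k-1$ distinct nonzero classes. So
$$W=\sum_{p\in\mathcal P}1_{n\bmod p\,\in\,\Omega_p}$$
vanishes on that event.

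Let $q$ be a prime of $\mathcal P$ or a product of two distinct such primes. All elements of $M$ are coprime to $q$. So, for $(r,q)=1$,
$$\Big|\mathbb P(n\equiv r\bmod q)-\frac1{\varphi(q)}\Big|\le E_q:=\frac1{\varphi(q)}\sum_{\chi\ne\chi_0}|\mathbb E\chi(m)|^2.$$
Passing to primitive characters and applying (LS2), we get
$$\sum_qE_q\ll(1+\lambda)x^{-1/100}\,\frac{x^{1/2}+x^{2/5}}{|M|}=x^{-1/100+o(1)}.$$
Since $k=x^{o(1)}$, expanding the square gives $\mathbb E(W-(k-1)\lambda)^2\le(k-1)\lambda+o(1)$. By Chebyshev's inequality,
$$\mathbb P(W=0)\le\frac{1+o(1)}{(k-1)\lambda}\le\frac{2+o(1)}{k\log10}.$$
This contradicts (7), because $\log10>2$.

## 5. Case III: one summand is very sparse

In Case III, (D) gives $F(x)\gg x$. Fix $0<\eta<1/10$ with $\theta(1+2\eta)<1/2-2\eta$. The next lemma uses only (1); compare the inverse sieve argument in [1].

**Lemma 3.** *Let $x$ be large, and let $U\subset A$ satisfy $1\le|U|\le x^{1/2-2\eta}$. Suppose that $\max U\le x^{1+\eta}$ in the additive problem, or $\max U\le x^\eta$ in the multiplicative problem. Then $B(x)\ll x/|U|$.*

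*Proof.* Consider the primes $p\in(x^{1/2-\eta},x^{1/2}]$. By (1), none divides $u\circ b$ with $u\in U$ and $b\in B\cap[2,x]$. In the multiplicative problem, none divides an element of $U$. So $B\cap[2,x]$ avoids $\nu(p)=|U\bmod p|$ classes modulo $p$. Now
$$\nu(p)\ge|U|-\#\{u<u'\text{ in }U:p\mid u'-u\},$$
and each difference has $O(1)$ prime factors in our range. Therefore
$$\sum_p\frac{\nu(p)}p\ge|U|\sum_p\frac1p-O(|U|^2x^{\eta-1/2})\gg|U|.$$
The lemma follows from (LS1). ∎

Until the end of §7, we assume that Theorem 3 fails. Thus (1) holds and $\mathcal F\setminus(A+B)$ has density zero. In particular, $A(x)B(x)\gg x$.

By (2), the smaller of $A(x),B(x)$ is at most $x^{\theta+o(1)}$, so the larger is at least $x^{1-\theta-o(1)}$. The difference $A(x)-B(x)$ changes by at most $1$ between consecutive integers, so it eventually has constant sign. We may therefore assume that $A(x)\le x^{\theta+o(1)}$ for all large $x$.

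Lemma 3, with $U=A\cap[0,x^{1+\eta}]$, now gives
$$A(x^{1+\eta})\ll x/B(x)\ll A(x).$$
Iterating, we obtain
$$A(x)\le(\log x)^{O(1)}.\tag{8}$$

Put
$$\varepsilon=\limsup_{t\to\infty}\frac{\log y(t)}{\log t}\in(0,1/2).$$
Take $x_0\to\infty$ along a sequence attaining the upper limit, and let $x=\lceil x_0\log^3x_0\rceil$. By monotonicity,
$$y(t)=x^{\varepsilon+o(1)}\quad\text{uniformly for }x/\log^2x\le t\le2x.\tag{9}$$
In §§6–7, $x$ tends to infinity along this sequence.

## 6. The sparse summand is not infinite

Suppose that $A$ is infinite. Put
$$A_x=A\cap[0,x],\qquad B_x=B\cap[1,x],\qquad k=|A_x|,\qquad\mu=\frac{k|B_x|}x.$$
Then $k\to\infty$ and $\mu\gg1$, and $k\le(\log x)^{O(1)}$ by (8). Let $(a,b)$ be uniform in $A_x\times B_x$. We will prove incompatible bounds for $\mu$.

Let $z=\exp\sqrt{\log x}$. Call a prime *good* if it exceeds $z$ and divides no nonzero element of $A_x-A_x$. At most $k^2\log x$ primes above $z$ are not good. Their reciprocals have sum at most $z^{-1+o(1)}$.

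**Lemma 4.** *We have*
$$\mathbb E\sum_{\substack{p\le y(2x)\\ p\text{ good}}}\frac{\log p}{\log x}1_{p\mid a+b}=1+o(1).$$

*Proof.* Call $n\le2x$ exceptional if at least one of the following holds:

- $n\le x/z$;
- for some $p>z$, either $p^2\mid n$, or $p\mid n$ and $p$ is not good;
- $n$ has a $z$-smooth divisor exceeding $H=\exp((\log x)^{3/4})$.

The first two conditions hold for at most $xz^{-1+o(1)}$ integers. By Rankin's trick with $\alpha=1/\log z$, the third holds for at most
$$2xH^{-\alpha}\prod_{p\le z}(1-p^{\alpha-1})^{-1}\le x\exp(-(\log x)^{1/4})(\log x)^{O(1)}$$
integers. Each value of $a+b$ has probability at most $1/|B_x|\ll k/x$. So $a+b$ is exceptional with probability $o(1)$.

If $a+b$ is not exceptional, then by (1) the sum in the lemma is $1+o(1)$. The sum is always $O(1)$. ∎

**Lemma 5.** *Fix $\beta>0$. Let $c_p\in[0,1]$ be supported on the good primes $p\le x^\beta$, and suppose that $\sigma^2:=\sum_pc_p^2/p=O(1)$. Put $g(n)=\sum_pc_p(1_{p\mid n}-1/p)$.*

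1. *If $\beta<1/2$, then $\mu\,|\mathbb Eg(a+b)|^2\le\sigma^2+o(1)$.*
2. *If $\beta<1/4$, then $\mathbb Eg(a+b)=o(1)$.*

*Proof.* The elements of $A_x$ are distinct modulo every good prime. Hence
$$Z(n):=\sum_{a\in A_x}g(n+a)=\sum_pc_p\Big(1_{n\in-A_x\ (\mathrm{mod}\ p)}-\frac kp\Big).$$
If the residues $n\bmod p$ were independent and uniform, the second moment of $Z$ would be at most $k\sigma^2$. Its fourth moment would be at most $3k^2\sigma^4+k\sigma^2$.

Let $j\in\{2,4\}$, with $j\beta<1$. We can expand $Z(n)^j$ into at most $(2kx^\beta)^j$ indicators of residue classes, with coefficients of modulus at most $1$. So the average of $Z(n)^j$ over $1\le n\le x$ differs from the moment in the independent model by $O((2kx^\beta)^j/x)=o(1)$.

By Jensen's inequality,
$$\mu k^{j-1}|\mathbb Eg(a+b)|^j=\frac{|B_x|}x|\mathbb EZ(b)|^j\le\frac1x\sum_{n\le x}Z(n)^j.$$
Taking $j=2$ gives the first claim. Taking $j=4$ gives $|\mathbb Eg(a+b)|^4\ll1/(\mu k)=o(1)$. ∎

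Fix $0<\gamma<\gamma'<\min(\varepsilon,1/4)$.

**A lower bound for $\mu$.** Let $w(n)$ count the good primes in $(x^\gamma,x^{\gamma'}]$ that divide $n$, and put $\lambda=\log(\gamma'/\gamma)$. Lemma 5(2) gives $\mathbb Ew(a+b)=\lambda+o(1)$.

The function $w$ is bounded on $[1,2x]$, and $A_x+B_x$ contains all but $o(x)$ elements of $\mathcal F\cap[1,x]$. Using (9) and (D), we get
$$\begin{aligned}\mu x(\lambda+o(1))=\sum_{a\in A_x,\,b\in B_x}w(a+b)&\ge\sum_{\substack{x^\gamma<p\le x^{\gamma'}\\p\text{ good}}}\Psi\big(x/p,\,y(x/\log x)\big)-o(x)\\&\ge\lambda x\,\rho\Big(\frac{1-\gamma}\varepsilon\Big)-o(x).\end{aligned}$$
Thus $\mu\ge\rho((1-\gamma)/\varepsilon)-o(1)$.

**An upper bound for $\mu$.** By Lemma 5(2), the primes $p\le x^\gamma$ contribute $\gamma+o(1)$ to the expectation in Lemma 4. The remaining primes therefore contribute $1-\gamma+o(1)$.

Now take $c_p=\log p/\log x$ on the good primes in $(x^\gamma,y(2x)]$. By Mertens' estimates and (9),
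$$\mathbb Eg(a+b)=(1-\gamma)-(\varepsilon-\gamma)+o(1)=1-\varepsilon+o(1),\qquad\sigma^2=\frac{\varepsilon^2-\gamma^2}2+o(1).$$
Combining Lemma 5(1) with the lower bound for $\mu$, we conclude that
$$\rho\Big(\frac{1-\gamma}\varepsilon\Big)\le\frac{\varepsilon^2-\gamma^2}{2(1-\varepsilon)^2}\qquad\text{for all }0<\gamma<\min(\varepsilon,1/4).\tag{10}$$

If $\varepsilon\le1/4$, let $\gamma\to\varepsilon$. Then (10) contradicts the positivity of $\rho$.

If $1/4<\varepsilon<1/2$, let $\gamma\to1/4$. Then
$$\rho\Big(\frac3{4\varepsilon}\Big)\le\frac{\varepsilon^2-1/16}{2(1-\varepsilon)^2}.\tag{11}$$
Both sides increase with $\varepsilon$. On each interval below, we evaluate the left side at the left endpoint and the right side at the right endpoint.

| Range of $\varepsilon$ | Left side of (11) is at least | Right side of (11) is at most |
|---|---|---|
| $[1/4,\,3/10]$ | $\rho(3)=0.0486\ldots$ | $11/392=0.0280\ldots$ |
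| $[3/10,\,3/8]$ | $\rho(5/2)=0.1303\ldots$ | $1/10$ |
| $[3/8,\,3/7]$ | $\rho(2)=0.3068\ldots$ | $95/512=0.1855\ldots$ |
| $[3/7,\,1/2]$ | $\rho(7/4)=0.4403\ldots$ | $3/8$ |

So (11) is false throughout, and $A$ cannot be infinite.

## 7. The sparse summand is not finite

Suppose that $k=|A|$ is finite. Put
$$u=1/\varepsilon>2,\qquad\delta=\rho(u)\le1-\log2<1/3.$$
Take $\gamma=\varepsilon/2$, fix $\gamma'\in(\gamma,\min(\varepsilon,1/4))$, and let $\lambda=\log(\gamma'/\gamma)$. Define
$$s(n)=1_{P^+(n)\le x^\varepsilon},\qquad w(n)=\frac1\lambda\sum_{x^\gamma<p\le x^{\gamma'}}1_{p\mid n}.$$

### The limiting process

Choose an integer $n\in[x/\log x,x]$ with probability proportional to $1/n$. For fixed $h$ and large $x$, the pair $(s(n+h),w(n+h))$ takes values in a fixed finite set. Pass to a subsequence along which all finite joint distributions of these pairs and of the residues $n\bmod p$ converge. Denote the limiting random variables by
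$$X_h=(s_h,w_h)\quad(h\in\mathbb Z),\qquad Y_p\in\mathbb Z/p\mathbb Z.$$
Put $g_h=w_h-1$. The process has the following properties.

**(a) Stationarity.** The $Y_p$ are independent and uniform. The joint law is invariant under the shift $(X_h,Y_p)\mapsto(X_{h+1},Y_p+1)$.

**(b) Dilation.** For every prime $p$, the law of $(X_{ph})_h$ conditioned on $Y_p=0$ equals the law of $(X_h)_h$.

Indeed, $s(pn)=s(n)$ and $w(pn)=w(n)$ once $x$ is large. Because the weights are logarithmic, the law of $pn$ is within $o(1)$, in total variation, of the law of $n$ conditioned on $p\mid n$.

**(c) Correlations of $s$.** By (D) and (T), $\mathbb Es_h=\delta$, and $\mathbb Es_hs_{h'}=\delta^2$ for $h\ne h'$.

**(d) Correlations of $w$.** We have $\mathbb Ew_0=1$, and $\mathbb Eg_{h_1}g_{h_2}g_{h_3}g_{h_4}=0$ whenever the $h_i$ are distinct.

Indeed, for $j\le4$ distinct shifts, the Chinese remainder theorem gives
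$$\mathbb E\prod_{i\le j}w(n+h_i)=\lambda^{-j}\sum_{\substack{x^\gamma<p_1,\dots,p_j\le x^{\gamma'}\\ \text{distinct}}}\frac1{p_1\cdots p_j}+O(x^{4\gamma'-1}\log x)=1+o(1).$$

**(e) Bias.** We have $\mathbb Ew_0s_0\ge\rho(u(1-\gamma))=\rho(u-\tfrac12)$.

To see this, write $n=pm$ for each prime $p$ in the definition of $w$. Then $s(n)=s(m)$ and $m\le x^{1-\gamma}$, and we apply (D) to $m$.

**(f) Covering.** Almost surely,
$$s_0\le\sum_{a\in A}\ \prod_{a'\in A\setminus\{a\}}s_{a'-a}.$$

Indeed, for each fixed $h$, we have $s(n+h)=1_{\mathcal F}(n+h)=1_{A+B}(n+h)$ with probability $1-o(1)$. This follows from (9), (D) and our assumption on $A+B$. If $n=a+b$, then $n+a'-a\in A+B$ for every $a'\in A$.

### A triple correlation

The next lemma is a form of Tao's entropy decrement argument [11], in the conditional version of Tao and Teräväinen [12]. We include the proof.

**Lemma 6.** *Let $\phi$ be a real function of $2J+1$ coordinates, and put $C(d)=\mathbb E\phi\big((X_{dh})_{|h|\le J}\big)$. Then*
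$$\sum_p\frac{|C(p)-C(1)|^2}p<\infty.$$

*Proof.* Write $\mathrm H$ for entropy and $\mathrm I$ for mutual information. For $m\ge1$, put
$$L_m=(4J+2)2^m,\quad\mathbf X_m=(X_1,\dots,X_{L_m}),\quad\mathbf Y_m=(Y_p)_{p<2^m},\quad e_m=\frac{\mathrm H(\mathbf X_m\mid\mathbf Y_m)}{L_m}.$$
A shift only permutes the possible values of $\mathbf Y_{m+1}$. So stationarity and subadditivity give
$$\mathrm H(\mathbf X_{m+1}\mid\mathbf Y_{m+1})\le2\mathrm H(\mathbf X_m\mid\mathbf Y_{m+1}).$$
By the chain rule and the independence of the $Y_p$,
$$\sum_{2^m\le p<2^{m+1}}\mathrm I(\mathbf X_m;Y_p)\le\mathrm H(\mathbf X_m\mid\mathbf Y_m)-\mathrm H(\mathbf X_m\mid\mathbf Y_{m+1})\le L_m(e_m-e_{m+1}).\tag{12}$$

Let $2^m\le p<2^{m+1}$. By (b),
$$C(1)-C(p)=\mathbb E\big[(p1_{Y_p=0}-1)\,\phi((X_{ph})_h)\big].$$
Shifting by $j$ and averaging over $pJ<j\le pJ+p$, we get
$$C(1)-C(p)=\mathbb E\sum_j\Big(1_{Y_p=-j}-\frac1p\Big)\phi\big((X_{j+ph})_h\big).$$
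All the indices $j+ph$ lie in $[1,L_m]$. So $\sum_j1_{Y_p=-j}\,\phi((X_{j+ph})_h)$ is a function of $(\mathbf X_m,Y_p)$, bounded by $\|\phi\|_\infty$. The last display is the difference between its expectation under the joint law and its expectation under the product of the marginals. Pinsker's inequality therefore gives
$$|C(1)-C(p)|^2\ll\mathrm I(\mathbf X_m;Y_p).$$
Divide by $p\asymp L_m$ and sum using (12). The resulting bound telescopes, and $e_m\ge0$. ∎

**Lemma 7.** *For all nonzero integers $h,h'$, not necessarily distinct, $\mathbb Eg_0s_hs_{h'}=0$.*

*Proof.* Put $C(d)=\mathbb Eg_0s_{dh}s_{dh'}$. We claim that
$$\frac1N\sum_{d\le N}C(d)^2\ll N^{-1/4}.\tag{13}$$
This implies $\sum_dC(d)^2/d<\infty$. By Lemma 6, $\sum_pC(1)^2/p$ then converges, so $C(1)=0$.

To prove (13), take an independent copy $(\tilde s_j,\tilde g_j)$ of the process. Put $G_j=g_j\tilde g_j$ and $S_j=s_j\tilde s_j$. These variables are bounded and jointly stationary. In $L^2$, we have
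$$C(d)^2=\mathbb EG_0S_{dh}S_{dh'}=\langle S_0,v_d\rangle,\qquad v_d:=G_{-dh'}S_{d(h-h')}.$$
By Cauchy–Schwarz and van der Corput's inequality,
$$\Big(\frac1N\sum_{d\le N}C(d)^2\Big)^2\ll N^{-1/2}+\max_{1\le r\le\sqrt N}\Big|\frac1N\sum_{d\le N}\langle v_{d+r},v_d\rangle\Big|.\tag{14}$$
Fix $r\ge1$. By stationarity,
$$\langle v_{d+r},v_d\rangle=\langle S_0S_{r(h-h')},\,v_d'\rangle,\qquad v'_d:=G_{-dh}G_{-dh-rh'}.$$
Moreover,
$$\langle v'_d,v'_{d'}\rangle=\big(\mathbb E\,g_{-dh}\,g_{-dh-rh'}\,g_{-d'h}\,g_{-d'h-rh'}\big)^2.$$
By (d), this vanishes unless $(d-d')h\in\{0,\pm rh'\}$. For each $d$, that leaves at most three values of $d'$. Hence $\|N^{-1}\sum_{d\le N}v'_d\|\ll N^{-1/2}$, uniformly in $r$. So the right side of (14) is $O(N^{-1/2})$, which proves (13). ∎

### The contradiction

Multiply (f) by $s_0$, keep one factor from each product, and apply (c). This gives $\delta\le k\delta^2$. Since $0<\delta<1/3$, we have $k\ge4$.

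Now use the probability measure $d\mathbb P^*=w_0\,d\mathbb P$. By Lemma 7 and (c), the variables $s_h$ with $h\ne0$ still have mean $\delta$ and are pairwise uncorrelated under $\mathbb P^*$. For each $a\in A$, Cantelli's one-sided inequality gives
$$\mathbb P^*\Big(\sum_{a'\ne a}s_{a'-a}=k-1\Big)\le\frac{(k-1)\delta(1-\delta)}{(k-1)\delta(1-\delta)+(k-1)^2(1-\delta)^2}=\frac\delta{k-1-(k-2)\delta}\le\frac{3\delta}{2k-1}.$$
By (e) and (f),
$$\rho(u-\tfrac12)\le\mathbb P^*(s_0=1)\le\frac{3k}{2k-1}\,\delta\le\frac{12}7\rho(u).\tag{15}$$

It remains to check that (15) is false. For $3/2\le t\le2$,
$$t\rho(t)=t(1-\log t)\le\tfrac9{10}=\tfrac9{10}\rho(t-1).$$
The function $\rho$ is convex on $[1,\infty)$, because $-\rho'(t)=\rho(t-1)/t$ is decreasing. So for $t\ge2$, the integral equation gives $t\rho(t)\le\frac12(\rho(t-1)+\rho(t))$, and hence $t\rho(t)\le\frac23\rho(t-1)$.

Therefore $-\rho'/\rho\ge10/9$ on $[3/2,\infty)$. Since $u>2$,
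$$\rho(u-\tfrac12)\ge e^{5/9}\rho(u)>1.74\,\rho(u)>\frac{12}7\rho(u).$$
This contradicts (15). Theorems 3 and 1 are proved. ∎

## 8. Case III of the multiplicative problem

Suppose that $A\cdot B\sim\mathcal F+1$, with $y$ in Case III. There are $\gg x$ pairs $(a,b)\in A\times B$ with $ab\le x$. In particular, $A(x)B(x)\gg x$. Lemma 3 and symmetry give
$$B(x)A(x^\eta)\ll x,\qquad A(x)B(x^\eta)\ll x.\tag{16}$$

Suppose first that both sets are infinite. Let $x$ be large and put $v=x^{\eta/2}$. After interchanging $A$ and $B$ if necessary, (16) gives
$$x\ll\sum_{a\in A,\ a\le\sqrt x}B(x/a)\ll\frac x{A(v)}\sum_{a\in A,\ a\le x}\frac1a.$$
The terms with $a\le v$ contribute at most $1+\log A(v)=o(A(v))$ to the last sum. By (16) and dyadic summation, the other terms contribute $O(\log x/B(v^\eta))$. Hence $A(v)B(v^\eta)\ll\log x$. This contradicts $A(v^\eta)B(v^\eta)\gg v^\eta$.

So we may assume that $A$ is finite. Let $Q=\prod_{a\in A}a$, and fix $a'\in A$ with $a'>1$. If $n\in\mathcal F$ is large and divisible by $Q$, then $n+1=ab$ forces $a=1$. Thus $n+1\in B$, and so $a'n+a'-1\in\mathcal F$.

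Take $M$ as in (6). In Case III, (D) gives $|M|\gg\sqrt x$. For $m,m'\in M$, apply the previous paragraph to $n=Qmm'$. It shows that $a'Qmm'+a'-1$ has no prime factor in $(T,2T]$, where $T=x^{1/2-\eta}$.

Hence, for each prime $p\in(T,2T]$, the products $mm'$ are coprime to $p$ and avoid a nonzero class modulo $p$. With $m$ uniform in $M$, orthogonality gives
$$1\le\sum_{\chi\bmod p,\ \chi\ne\chi_0}|\mathbb E\chi(m)|^2.$$
Summing over these primes and applying (LS2), we obtain
$$\frac T{\log T}\ll\frac{T^2+\sqrt x}{|M|}\ll Tx^{-\eta}+1.$$
This is false for large $x$. Theorem 2 is proved. ∎
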